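\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Orbital and Asymptotic Stability in $L^2$ of the Solitary Waves of fKdV and ILW}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the fractional Korteweg-de Vries equation (fKdV) with dispersion of order $1\leq\alpha<2$, and the Intermediate Long Wave equation (ILW) at any depth. We prove that their ground state solitary waves, of any speed, are orbitally and asymptotically stable under perturbations that are small only in $L^2$. This extends to both families the theorems of Martel-Merle and Merle-Vega for the Korteweg-de Vries equation and of Kenig-Martel for the Benjamin-Ono equation (BO). The central point is that the linearized flow has no embedded eigenvalues. We deduce this from a virial identity in the frequency variable, which has a sign when the Fourier transform of the wave is log-concave in $\xi$ and log-convex in $\xi^2$. For $1<\alpha<2$, where the wave is not explicit, the first property is obtained by a fixed point argument. The second one is transferred from BO through the convergence of solitary waves as $\alpha$ varies. Integrability plays no role.
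\end{abstract}

\section{Introduction}
Our subject is the long-time behavior of real-valued solutions of
\begin{equation}\label{Eq: main}
    \partial_tu-\partial_xMu+\partial_x(u^2)=0,\quad (x,t)\in\R\times\R,
\end{equation}
where $M$ is the Fourier multiplier with one of the symbols
\begin{equation}\label{Eq: symbols}
    m(\xi)=|\xi|^\alpha,\quad 1\leq\alpha<2,\qquad\text{or}\qquad m(\xi)=\xi\coth(\delta\xi)-\frac1\delta,\quad\delta>0.
\end{equation}
The first choice gives the fractional Korteweg-de Vries equation (fKdV), also called the dispersion generalized Benjamin-Ono equation. The second gives the Intermediate Long Wave equation (ILW), a model for internal waves in a fluid of finite depth; see \cite{Saut}. Each family joins the Benjamin-Ono equation (BO, $m=|\xi|$) to the Korteweg-de Vries equation (KdV, $m=\xi^2$).

A solitary wave is a solution $u=Q_c(x-ct)$, $c>0$, with a decaying profile, so that
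\begin{equation}\label{Eq: profile}
    MQ_c+cQ_c=Q_c^2.
\end{equation}
The profiles of KdV and BO are $\frac{3c}{2}\operatorname{sech}^2(\sqrt c\,x/2)$ and $2c/(1+c^2x^2)$. That of ILW, due to Joseph \cite{Joseph}, is
\begin{equation}\label{Eq: Joseph}
    Q_c(x)=\frac{k\sin(k\delta)}{\cosh(kx)+\cos(k\delta)},\qquad c=\frac1\delta-k\cot(k\delta),\quad 0<k<\frac\pi\delta.
\end{equation}
For fKdV with $1<\alpha<2$ no formula is known, and $Q_c$ stands for the ground state, which is unique and nondegenerate by the work of Frank and Lenzmann \cite{FL}. All these waves are orbitally stable in the energy space \cite{AB,ABH,BSS,FL,LPS,Weinstein}. Asymptotic stability is the finer assertion that the perturbation is eventually left behind, so that the solution converges, around the wave and ahead of it, to a solitary wave of nearby speed.

For KdV, Pego and Weinstein \cite{PW} proved asymptotic stability for exponentially localized perturbations, and Martel and Merle \cite{MM} proved it in $H^1$. Merle and Vega \cite{MV} obtained orbital and asymptotic stability in $L^2$ by means of the Miura transform; see \cite{MT} for another proof. For BO, Kenig and Martel \cite{KM} proved asymptotic stability in $H^{1/2}$, relying on identities satisfied by the explicit profile. Orbital stability below the energy space follows from integrability \cite{BKV}. Between the two endpoints, the closest result that we know is that of Kenig, Martel and Robbiano \cite{KMR}. They treat the $L^2$-critical power, and prove by perturbation a linear Liouville theorem for $\alpha$ close to $2$. As far as we are aware, asymptotic stability has remained open, even in the energy space, for fKdV with $1<\alpha<2$ and for ILW. The same is true of orbital stability in $L^2$ for fKdV with $1<\alpha<2$.

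The obstacle is spectral. The linearized flow is generated by $\partial_x\Lc_c$, where $\Lc_c:=M+c-2Q_c$, and its essential spectrum is the imaginary axis. A nonzero eigenvalue on this axis would describe an oscillation that travels with the wave forever, and the coercivity behind orbital stability does not exclude it. For generalized KdV equations, Martel \cite{Martel} excluded it by a virial identity with weight $-Q_c'/Q_c$ for the dual variable $v=\Lc_cw$. This weight is not monotone when $Q_c$ decays algebraically. We keep the dual variable but place the weight on the Fourier side. The sign of the resulting identity depends on the shape of $\widehat{Q_c}$, which must then be determined without a formula.

For this we start from the recent work of Yupanqui \cite{Yupanqui} on orbital stability for the generalized ILW equation, which develops an idea of Albert, Bona and Henry \cite{ABH}. There, variational solitary waves are shown to converge when the dispersion approaches that of a better understood model, and nondegeneracy and other spectral information are imported from the limit. We use this mechanism to import from BO the fact that the profile is a superposition of Gaussians. The argument can be restarted at every $\alpha$ that has been reached, so it covers the whole interval $[1,2)$. We also need $\widehat{Q_c}$ to be log-concave. This is the PF(2) property of Albert and Bona \cite{AB,Albert}, whose verification has depended on explicit profiles, as is pointed out in \cite{Yupanqui}.

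Our contributions are the following.
\begin{itemize}
    \item For $1<\alpha<2$, the Fourier transform of the ground state of fKdV is positive and strictly log-concave (Theorem \ref{Th: log-concave}), and the ground state is a superposition of Gaussians (Theorem \ref{Th: Gaussian}).
    \item For all the symbols \eqref{Eq: symbols} and all speeds, $\partial_x\Lc_c$ has no nonzero imaginary eigenvalue (Theorem \ref{Th: virial}).
    \item For all the symbols \eqref{Eq: symbols} and all speeds, $Q_c$ is orbitally and asymptotically stable in $L^2$ (Theorem \ref{Th: main}). That is, given $0<\gamma<c$, a solution which starts at a small $L^2$-distance $\epsilon$ from $Q_c$ stays within $C\epsilon$ of its translates, and converges in $L^2(x>\gamma t)$ to a translated solitary wave. No decay or smoothness of the perturbation is assumed.
\end{itemize}
We include BO because the proof covers it at no cost; our claims of novelty concern $1<\alpha<2$ and ILW.

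As for notation, $|\cdot|_q$ is the norm of $L^q(\R)$, $\jp{f,h}:=\int f\bar h$, $\jp{x}:=(1+x^2)^{1/2}$ and $y_+:=\max\{y,0\}$. We write $A\lesssim B$ for $A\leq CB$. We set $\widehat f(\xi):=\frac1{2\pi}\int f(x)e^{-ix\xi}dx$, so that $\widehat{fh}=\widehat f*\widehat h$. For ILW we put $\alpha:=1$. Finally, for $j\in\Z$, we let $I_j:=(j-1,j+1)$ and
\begin{equation*}
    [f]_j^2:=\iint_{I_j\times I_j}\frac{|f(x)-f(x')|^2}{|x-x'|^2}\,dx\,dx',\qquad e_j(f):=[f]_j^2+\int_{I_j}|f|^2=\|f\|_{H^{1/2}(I_j)}^2.
\end{equation*}

Section \ref{Sec: prelim} states the results taken from the literature, and Section \ref{Sec: dispersive} proves one weighted estimate for $M$. Log-concavity is the object of Section \ref{Sec: existence}, and the transfer from BO is carried out in Section \ref{Sec: convergence}. The spectral analysis and the stability theorem occupy Section \ref{Sec: stability}.

\section{Preliminaries}\label{Sec: prelim}
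We recall here some facts on the equations, on their solitary waves, and on superpositions of Gaussians.

\subsection{The fKdV and ILW equations}
Both symbols have the form $m(\xi)=\int(1-\cos\xi z)J(z)\,dz$, where $J(z)$ is a positive multiple of $|z|^{-1-\alpha}$ for fKdV, and $J(z)=\frac{\pi}{4\delta^2}\sinh^{-2}(\frac{\pi z}{2\delta})$ for ILW. Thus
\begin{equation}\label{Eq: Levy}
    Mf(x)=\frac12\int\big(2f(x)-f(x+z)-f(x-z)\big)J(z)\,dz.
\end{equation}
The kernel is even, decreasing in $|z|$, and satisfies
\begin{equation}\label{Eq: J}
    0<J(z)\lesssim|z|^{-1-\alpha}\quad(z\neq0),\qquad |zJ'(z)|\gtrsim z^{-2}\quad(0<|z|\leq2).
\end{equation}

\begin{theorem}[\textbf{Global well-posedness}]\label{Th: GWP}
For real data in $H^\infty$, equation \eqref{Eq: main} has a unique solution in $C(\R;H^\infty)$. For every $T>0$, the solution map extends continuously from real data in $L^2$ to $C([-T,T];L^2)$, and $|u(t)|_2$ is conserved.
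\end{theorem}
\begin{proof}
See \cite{IK} for BO, \cite{HIKK} for $1<\alpha<2$, and \cite{ABFS,IS,CLOP} for ILW.
\end{proof}

\subsection{Known results for the solitary waves}
For $1\leq\alpha<2$ and $f\in H^{\alpha/2}\setminus\{0\}$, let
\begin{equation*}
    E_\alpha(f):=\jp{(1+|D|^\alpha)f,f},\qquad \mathcal J_\alpha(f):=\frac{E_\alpha(f)}{|f|_3^2},\qquad j_\alpha:=\inf\mathcal J_\alpha.
\end{equation*}
The Morse index of an operator is the number of its negative eigenvalues, counted with multiplicity.

\begin{theorem}[\textbf{Frank-Lenzmann, Frank-Lenzmann-Silvestre}]\label{Th: FL}
Let $1\leq\alpha<2$. The equation
\begin{equation}\label{Eq: ground state}
    |D|^\alpha Q+Q=Q^2
\end{equation}
has exactly one even, nonnegative solution $Q^{(\alpha)}\in H^{\alpha/2}$ for which $|D|^\alpha+1-2Q$ has Morse index one. The kernel of this operator is spanned by the derivative of $Q^{(\alpha)}$. Moreover, $Q^{(\alpha)}\in H^\infty$ is decreasing in $|x|$, satisfies $0<Q^{(\alpha)}\lesssim\jp x^{-1-\alpha}$, and is the only even, nonnegative solution of \eqref{Eq: ground state} that minimizes $\mathcal J_\alpha$.
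\end{theorem}
\begin{proof}
See \cite{FL}, and \cite{FLS} for uniqueness under the Morse index condition.
\end{proof}

Uniqueness without the condition on the index is studied in the recent preprint \cite{JZZ}, which we do not use. We have $Q^{(1)}=2/(1+x^2)$. From now on, $Q_c(x):=cQ^{(\alpha)}(c^{1/\alpha}x)$ for fKdV, $Q_c$ is given by \eqref{Eq: Joseph} for ILW, and $\Lambda Q_c:=\partial_cQ_c$.

\begin{proposition}[\textbf{The solitary wave operator}]\label{Prop: L}
For both models and every $c>0$,
\begin{equation*}
    \ker\Lc_c=\operatorname{span}\{Q_c'\},\qquad\Lc_c\Lambda Q_c=-Q_c,\qquad\jp{\Lambda Q_c,Q_c}>0.
\end{equation*}
Moreover, $\jp{\Lc_cf,f}>0$ for every nonzero $f\in H^{\alpha/2}$ orthogonal to $Q_c$ and $Q_c'$.
\end{proposition}
\begin{proof}
The operator $\Lc_c$ has Morse index one and the stated kernel, by Theorem \ref{Th: FL} for fKdV and by \cite{AB} for ILW. The second identity is the $c$-derivative of \eqref{Eq: profile}. The quantity $|Q_c|_2^2$ is a multiple of $c^{2-1/\alpha}$ for fKdV and equals $2ck\delta$ for ILW, so its $c$-derivative is positive. Hence the form of $\Lc_c$ is negative on $\Lambda Q_c$. On the $\Lc_c$-orthogonal complement of $\Lambda Q_c$, which is $\{Q_c\}^\perp$, it is therefore nonnegative and vanishes only on the kernel.
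\end{proof}

\subsection{Gaussian mixtures}
\begin{definition}[\textbf{Gaussian mixture}]
We denote by $\mathcal G$ the set of $f\in L^2$ such that $f(x)=\int_{(0,\infty)}e^{-sx^2}d\nu(s)$ for $x\neq0$, for some nonnegative measure $\nu$.
\end{definition}

\begin{lemma}\label{Lemma: G}
Let $1\leq\alpha<2$.
\begin{enumerate}
    \item If $f_n\in\mathcal G$ converge in $L^3$ to $f\in L^2$, then $f\in\mathcal G$.
    \item If $f\in\mathcal G\cap H^{1/2}$, then $(1+|D|^\alpha)^{-1}f^2\in\mathcal G\cap H^\alpha$.
    \item A bounded subset of $H^{1/2}$ made of even functions which are non-increasing in $|x|$ is precompact in $L^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Bernstein's theorem \cite{SSV}, an even $f\in L^2$ lies in $\mathcal G$ if and only if $r\mapsto f(\sqrt r)$ is completely monotone. This property is preserved by products and by point-wise limits. Since convex functions that converge a.e.\ on $(0,\infty)$ converge everywhere, item 1 follows. The function $(1+r^{\alpha/2})^{-1}$ is completely monotone, so $(1+|D|^\alpha)^{-1}$ is an average of heat operators. These map Gaussians to Gaussians, which gives item 2. Item 3 follows from Rellich's theorem and the bound $0\leq f(x)\leq|f|_2|x|^{-1/2}$.
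\end{proof}

\section{An upper estimate for the dispersive term}\label{Sec: dispersive}
The next inequality is the source of local smoothing. Estimates of this type appear in \cite{KM,KMR}; the proof below treats both models at once.

\begin{lemma}\label{Lemma: dispersive}
For $A\geq1$ and $y\in\R$, let $\varphi(x):=\frac12+\frac1\pi\arctan\frac{x-y}A$. There is $C>0$, independent of $A$ and $y$, such that, for every real $f\in H^\infty$,
\begin{equation*}
    2\int\varphi f\,\partial_xMf\leq\frac CA\int\varphi'f^2-\frac1C\sum_j\varphi'(j)[f]_j^2.
\end{equation*}
\end{lemma}
\begin{proof}
Let $J_n:=\min\{J,n\}\in W^{1,1}$ and $M_nf:=|J_n|_1f-J_n*f$. The kernel
\begin{equation*}
    k_n(x,x'):=-J_n'(x-x')\big(\varphi(x)-\varphi(x')\big)
\end{equation*}
is symmetric and nonnegative, and $\int k_n(x,x')\,dx'=(J_n*\varphi')(x)$. Therefore
\begin{align*}
    2\int\varphi f\,\partial_xM_nf&=-|J_n|_1\int\varphi'f^2+\iint k_n(x,x')f(x)f(x')\\
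    &=-\int(M_n\varphi')f^2-\frac12\iint k_n(x,x')\big(f(x)-f(x')\big)^2.
\end{align*}
The function $\psi:=\jp x^{-2}$ satisfies $|\psi''|\lesssim\psi$ and $\psi*\psi\lesssim\psi$. Splitting at $|z|=1$, we get
\begin{equation*}
    \int|2\psi(x)-\psi(x+z)-\psi(x-z)|\,|z|^{-1-\alpha}dz\lesssim\psi(x).
\end{equation*}
By \eqref{Eq: Levy}, \eqref{Eq: J} and scaling, $|M_n\varphi'|\lesssim A^{-\alpha}\varphi'$ uniformly in $n$. Now let $n\to\infty$. The kernels $k_n$ increase to a limit which, by \eqref{Eq: J}, is $\gtrsim\varphi'(j)|x-x'|^{-2}$ on $I_j\times I_j$. No point belongs to more than two of these squares, and the lemma follows.
\end{proof}

\section{Existence of solitary waves with log-concave Fourier transform}\label{Sec: existence}
In this section $m=|\xi|^\alpha$ with $1<\alpha<2$. In terms of $g=\widehat Q$, equation \eqref{Eq: ground state} reads $g*g=(1+m)g$. We take $h=-(\log g)''$ as the unknown, solve a problem in which $h$ is confined between two obstacles, and show that the obstacles are never touched. We then identify the solution with the ground state.

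For $\xi>0$, set
\begin{equation*}
    \kappa:=\alpha(\alpha-1),\qquad d:=\frac{m'}{1+m},\qquad\xi_*:=(\alpha-1)^{1/\alpha}.
\end{equation*}
Then $m''=\kappa m/\xi^2$ and $d'=\alpha\xi^{\alpha-2}(\alpha-1-m)/(1+m)^2$. Hence $d'>0$ exactly on $(0,\xi_*)$, and $d(\xi_*)=(\alpha-1)/\xi_*\leq1$. The obstacles are
\begin{equation*}
    \underline h:=(d')_+,\qquad\overline h:=\min\big\{\kappa\xi^{-2},\ (d')_++12\big\}.
\end{equation*}
They are continuous and integrable on $(0,\infty)$, and $\underline h<\overline h$ because $d'<m''/m$. Let
\begin{equation*}
    \mathcal C:=\{h\in L^1(0,\infty):\ \underline h\leq h\leq\overline h\}.
\end{equation*}
Given $h\in\mathcal C$, extend it evenly and define
\begin{equation*}
    \ell(\xi):=\int_0^\xi h,\qquad g(\xi):=g(0)\exp\Big(-\int_0^\xi\ell\Big),\qquad P:=\frac{g*g}{g},
\end{equation*}
where $g(0)>0$ is fixed by $\int g^2=g(0)$. The function $\ell$ is odd, bounded and non-decreasing, and
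\begin{equation}\label{Eq: ell lower}
    \ell(\xi)\geq d(\xi_*)\geq\frac{\alpha-1}{\xi}\geq\frac{\kappa}{2\xi},\qquad\xi\geq\xi_*.
\end{equation}
Thus $g$ is even and $C^1$, and $g,g'$ decay exponentially, uniformly over $\mathcal C$. Also, $P(0)=1$ and $P'(0)=0$. For fixed $\xi$, consider the following functions of $\eta$:
\begin{equation*}
    p:=\frac{g(\eta)g(\xi-\eta)}{g(\xi)},\qquad X:=\ell(\xi)-\ell(\eta),\qquad Y:=\ell(\xi)-\ell(\xi-\eta).
\end{equation*}
Note that $\partial_\eta p=(X-Y)p$. From $(g*g)'=g*g'$ and $(g*g)''=g'*g'$ we obtain
\begin{equation}\label{Eq: P}
    P=\int p\,d\eta,\qquad P'=\int Yp\,d\eta,\qquad P''=hP+\Gamma,\quad\text{where}\quad\Gamma(\xi):=\int XYp\,d\eta.
\end{equation}
The function $\Gamma$ is continuous on $\R$.

\begin{lemma}[\textbf{A priori estimates}]\label{Lemma: a priori}
For every $h\in\mathcal C$:
\begin{enumerate}
    \item $\lambda:=-(\log(g*g))''$ satisfies $0<\lambda\leq9$ on $\R$;
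    \item $\Gamma(\xi)>-\kappa\xi^{-2}$ for $\xi>0$;
    \item $\Gamma(\xi)\leq\kappa\xi^{-2}\big(\xi P'(\xi)-P(\xi)+1\big)$ for $\xi\geq\xi_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Item 1.} Take expectations with respect to the probability density $q:=p/P(\xi)$, and let $U:=\ell(\eta)$ and $V:=\ell(\xi-\eta)$. Then $\lambda(\xi)=-\operatorname{Cov}(U,V)$. This is positive, because $U$ is non-decreasing, $V$ is non-increasing, neither is constant, and $q>0$. Since $q'=-(U-V)q$,
\begin{equation*}
    4\lambda(\xi)\leq\mathcal I:=\int(U-V)^2q=\int(U-V)'q=2\int hq.
\end{equation*}
Moreover, $2|q|_\infty\leq|q'|_1\leq\sqrt{\mathcal I}$. The upper obstacle gives $\int hq\leq12+2d(\xi_*)|q|_\infty\leq12+\sqrt{\mathcal I}$. Hence $\mathcal I\leq24+2\sqrt{\mathcal I}$, that is, $\mathcal I\leq36$.

\emph{Item 2.} For $y>0$, put $b(y):=p(-y)=g(y)g(\xi+y)/g(\xi)$ and $Z(y):=\ell(\xi+y)-\ell(\xi)\geq0$. The regions $\eta<0$ and $\eta>\xi$ contribute equally to $\Gamma$, so $\Gamma=\Gamma_1-\Gamma_2$, with
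\begin{equation*}
    \Gamma_1:=\int_0^\xi XYp\,d\eta\geq0,\qquad\Gamma_2:=2\int_0^\infty\big(\ell(\xi)+\ell(y)\big)Zb\,dy.
\end{equation*}
Let $B:=2\int_0^\infty b$ and $\Delta(y):=\int_0^y(\ell(\xi+s)-\ell(s))\,ds\geq0$. Since $be^\Delta=g^2/g(0)$, the normalization of $g$ gives
\begin{equation}\label{Eq: B}
    1-B=2\int_0^\infty(e^\Delta-1)b\geq2\int_0^\infty\Delta\,b\geq0.
\end{equation}
Also, $-b'=(\ell(y)+\ell(\xi+y))b\geq(\ell(y)+\ell(\xi))b$. Integrating by parts,
\begin{equation*}
    \Gamma_2\leq2\int_0^\infty h(\xi+y)b(y)\,dy<\kappa\xi^{-2}B\leq\kappa\xi^{-2}.
\end{equation*}

\emph{Item 3.} For $0<\eta<\xi$, the bound $0\leq h(s)\leq\kappa s^{-2}$ yields
\begin{equation*}
    0\leq\eta X\leq\frac\kappa\xi(\xi-\eta),\qquad0\leq(\xi-\eta)Y\leq\frac\kappa\xi\eta.
\end{equation*}
Multiplying these by $Y$ and $X$, respectively, and adding, we get $XY\leq\kappa\xi^{-2}(\eta X+(\xi-\eta)Y)$. Now
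\begin{equation*}
    \big(\eta X+(\xi-\eta)Y\big)p=\xi Yp+\eta\,\partial_\eta p.
\end{equation*}
This function is invariant under $\eta\mapsto\xi-\eta$. Its integral over $\R$ is $\xi P'-P$, and its integral over $(-\infty,0)$ is $-\xi\int_0^\infty Zb-B/2$. Therefore
\begin{equation}\label{Eq: Gamma1}
    \Gamma_1\leq\frac\kappa{\xi^2}\Big(\xi P'-P+B+2\xi\int_0^\infty Zb\Big).
\end{equation}
Next, $\Delta(y)\geq y(\ell(\xi)-\ell(y))_+$ and $Z(y)\leq\kappa y/\xi^2$, so that $\kappa\xi^{-2}\Delta\geq(\ell(\xi)-\ell(y))Z$. By \eqref{Eq: B} and \eqref{Eq: ell lower},
\begin{equation*}
    \Gamma_2+\frac\kappa{\xi^2}(1-B)\geq4\ell(\xi)\int_0^\infty Zb\geq\frac{2\kappa}\xi\int_0^\infty Zb.
\end{equation*}
Subtracting this from \eqref{Eq: Gamma1} proves item 3.
\end{proof}

\begin{proposition}\label{Prop: fixed point}
There is $h\in\mathcal C$, continuous and with $\underline h<h<\overline h$ on $(0,\infty)$, such that $g*g=(1+m)g$.
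\end{proposition}
\begin{proof}
\emph{Step 1: the obstacle problem.} Define $\mathcal T:\mathcal C\to\mathcal C$ by
\begin{equation*}
    \mathcal Th:=\max\big\{\underline h,\min\{\tilde h,\overline h\}\big\},\qquad\tilde h:=\frac{m''-\Gamma}P.
\end{equation*}
Since $\overline h\in L^1$, the functions $\ell$ form a compact set for uniform convergence on $\R$. If they converge uniformly along a sequence $h_n$, then $P$ and $\Gamma$ converge point-wise, and hence $\mathcal Th_n$ converges in $L^1$, by dominated convergence. So $\mathcal T$ is continuous and has precompact range. The set $\mathcal C$ is closed and convex, and Schauder's theorem gives a fixed point $h$. It is continuous on $(0,\infty)$, because $\tilde h$ is.

\emph{Step 2: no contact near the origin.} By \eqref{Eq: P}, $P''=O(\xi^{\alpha-2})$, and so $P=1+O(\xi^\alpha)$ as $\xi\to0^+$. Since $2\alpha-2>0$,
\begin{equation*}
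    \tilde h-d'=m''\Big(\frac1P-\frac1{1+m}\Big)+d^2-\frac\Gamma P\longrightarrow-\Gamma(0)=\lambda(0)\in(0,9].
\end{equation*}
As $d'=o(\xi^{-2})$, we have $\underline h<\tilde h<\overline h$ for small $\xi>0$.

\emph{Step 3: no first contact.} Suppose that these strict inequalities first fail at $\xi_1\in(0,\infty)$. On $(0,\xi_1]$ we have $h=\tilde h$, so $P''=m''$ by \eqref{Eq: P}, and therefore $P=1+m$. We now evaluate at $\xi_1$ and apply the three items of Lemma \ref{Lemma: a priori} in turn. First, $d'=(\log P)''=h-\lambda$, so that $d'<h<d'+12$. Second,
\begin{equation*}
    (1+m)h=m''-\Gamma<\kappa\xi_1^{-2}(m+1).
\end{equation*}
Third, if $\xi_1\geq\xi_*$, then
\begin{equation*}
    (1+m)h\geq m''-\kappa\xi_1^{-2}(\alpha-1)m=(2-\alpha)m''>0.
\end{equation*}
Thus $\underline h<\tilde h<\overline h$ at $\xi_1$, a contradiction. Hence $h=\tilde h$ and $P=1+m$ everywhere.
\end{proof}

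\begin{theorem}[\textbf{Log-concavity}]\label{Th: log-concave}
For $1<\alpha<2$, the Fourier transform $g$ of $Q^{(\alpha)}$ is positive and $C^1$, the quotient $g'/g$ is bounded, and
\begin{equation*}
    0<-(\log g)''(\xi)<\alpha(\alpha-1)\xi^{-2},\qquad\xi\neq0.
\end{equation*}
\end{theorem}
\begin{proof}
Let $g$ be given by Proposition \ref{Prop: fixed point}, and define $Q$ by $\widehat Q=g$. Then $Q\in H^\infty$ is real and even and solves \eqref{Eq: ground state}, so $Q=(1+M)^{-1}Q^2\geq0$. By Theorem \ref{Th: FL}, it suffices to show that $\Lc=M+1-2Q$ has Morse index one. That log-concavity implies this is a result of Albert \cite{Albert}; we give a short proof.

The operator $\mathcal Pf:=(g*(gf))/(g*g)$ is a self-adjoint contraction on $L^2(\mu)$, where $d\mu=(1+m)g^2d\xi$. If $\widehat v=gf$, then $\jp{\Lc v,v}=2\pi\jp{(1-2\mathcal P)f,f}_{L^2(\mu)}$. We have $\mathcal P1=1$ and, by symmetry, $\mathcal P\xi=\xi/2$. For $\xi'>\xi$, the ratio $g(\xi'-\eta)/g(\xi-\eta)$ is non-decreasing in $\eta$, so $\mathcal P$ preserves non-decreasing functions.

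If $f$ is real with Lipschitz constant $1$, we apply this to $\xi\pm f$ and find that $\mathcal Pf$ has Lipschitz constant at most $1/2$. Hence $\|\mathcal P^nf\|_{L^2(\mu)}=O(2^{-n})$ for every Lipschitz $f$ with $\int f\,d\mu=0$. By the spectral theorem and density, $\mathcal P\leq1/2$ on the orthogonal complement of the constants. So $\Lc\geq0$ on a subspace of codimension one, while $\jp{\Lc Q,Q}=-\int Q^3<0$.
\end{proof}

\section{Convergence of solitary waves}\label{Sec: convergence}
We now show that $Q^{(\alpha)}\in\mathcal G$. For each $\alpha$ we construct a solution in $\mathcal G$ and compare it with the ground state through a limit in $\alpha$, following the variational convergence scheme of \cite{Yupanqui}; continuation in $\alpha$ goes back to \cite{FL}. We use that $2E_\alpha\geq E_1$, and that a nonzero, nonnegative solution $f\in H^{\alpha/2}$ of \eqref{Eq: ground state} satisfies
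\begin{equation}\label{Eq: Nehari}
    E_\alpha(f)=|f|_3^3,\qquad\mathcal J_\alpha(f)=|f|_3.
\end{equation}

\begin{lemma}\label{Lemma: G solution}
For $1\leq\alpha<2$, equation \eqref{Eq: ground state} has a solution $R^{(\alpha)}$ which minimizes $\mathcal J_\alpha$ over $(\mathcal G\cap H^{\alpha/2})\setminus\{0\}$.
\end{lemma}
\begin{proof}
By items 1 and 3 of Lemma \ref{Lemma: G}, there is a minimizer $f$ with $|f|_3=1$. By item 2, $\tilde f:=(1+|D|^\alpha)^{-1}f^2$ is a competitor. The inequalities of H\"older and Cauchy-Schwarz give
\begin{equation*}
    E_\alpha(\tilde f)=\int f^2\tilde f\leq|\tilde f|_3,\qquad 1=\jp{(1+|D|^\alpha)\tilde f,f}^2\leq E_\alpha(\tilde f)E_\alpha(f).
\end{equation*}
Thus $\mathcal J_\alpha(\tilde f)\leq1/E_\alpha(\tilde f)\leq\mathcal J_\alpha(f)$. Equality must hold, so $\tilde f$ is a positive multiple of $f$, and a multiple of $f$ solves \eqref{Eq: ground state}.
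\end{proof}

\begin{lemma}[\textbf{Convergence to the ground state}]\label{Lemma: convergence}
Let $\alpha_n\to\alpha$ in $[1,2)$. Let $f_n\in H^{\alpha_n/2}$ be nonzero solutions of \eqref{Eq: ground state} with exponent $\alpha_n$, even and non-increasing in $|x|$, such that $\mathcal J_{\alpha_n}(f_n)\leq\mathcal J_{\alpha_n}(Q^{(\alpha)})$. Then $f_n\to Q^{(\alpha)}$ in $L^3$.
\end{lemma}
\begin{proof}
Since $Q^{(\alpha)}\in H^\infty$, we have $\mathcal J_{\alpha_n}(Q^{(\alpha)})\to j_\alpha$. By \eqref{Eq: Nehari}, $f_n$ is bounded in $H^{1/2}$ and $|f_n|_3\geq j_1/2$. So every subsequence has a further subsequence converging, in $L^3$ and weakly in $L^2$, to some even $f\geq0$, $f\neq0$. Testing with Schwartz functions shows that $f$ solves \eqref{Eq: ground state}. The symbols converge locally uniformly, so $E_\alpha(f)\leq\liminf E_{\alpha_n}(f_n)$. Hence $\mathcal J_\alpha(f)\leq j_\alpha$, and $f=Q^{(\alpha)}$ by Theorem \ref{Th: FL}.
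\end{proof}

\begin{theorem}[\textbf{Transfer from BO}]\label{Th: Gaussian}
For every $1\leq\alpha<2$, we have $Q^{(\alpha)}\in\mathcal G$.
\end{theorem}
\begin{proof}
Let $\mathcal A:=\{\alpha\in[1,2):Q^{(\alpha)}\in\mathcal G\}$. It contains $1$, because $Q^{(1)}=2\int_0^\infty e^{-s}e^{-sx^2}ds$. It is closed in $[1,2)$, by Lemma \ref{Lemma: convergence} with $f_n=Q^{(\alpha_n)}$ and item 1 of Lemma \ref{Lemma: G}. It remains to show that it is open.

Otherwise there are $\alpha_n\notin\mathcal A$ converging to $\alpha\in\mathcal A$. The functions $Q_n:=Q^{(\alpha_n)}$ and $R_n:=R^{(\alpha_n)}$ are then distinct. Since $Q^{(\alpha)}$ is a competitor in both minimization problems, Lemma \ref{Lemma: convergence} shows that both sequences converge to $Q^{(\alpha)}$ in $L^3$. The even functions $v_n:=(Q_n-R_n)/|Q_n-R_n|_3$ satisfy
\begin{equation*}
    (1+|D|^{\alpha_n})v_n=(Q_n+R_n)v_n,\qquad\frac{j_1}2\leq E_{\alpha_n}(v_n)=\int(Q_n+R_n)v_n^2\lesssim1.
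\end{equation*}
Along a subsequence, $v_n\to v$ weakly in $H^{1/2}$ and strongly in $L^3_{\rm loc}$. The last integral then tends to $2\int Q^{(\alpha)}v^2$, so $v\neq0$. But $v$ is even and $(|D|^\alpha+1-2Q^{(\alpha)})v=0$, which contradicts Theorem \ref{Th: FL}.
\end{proof}

We gather what is needed in the sequel.

\begin{corollary}[\textbf{Shape of the solitary waves}]\label{Cor: shape}
For both models and every $c>0$, the function $g:=\widehat{Q_c}$ is even, positive and exponentially decaying, and:
\begin{itemize}
    \item[(P1)] $g$ is log-concave on $\R$, and $\ell:=-g'/g$ is bounded and is positive on $(0,\infty)$;
    \item[(P2)] $r\mapsto g(\sqrt r)$ is log-convex on $(0,\infty)$.
\end{itemize}
Moreover, for every $n\geq0$, locally uniformly in $c$,
\begin{equation}\label{Eq: decay}
    |\partial_x^nQ_c|+|\partial_x^n\Lambda Q_c|\lesssim\jp x^{-2-n}.
\end{equation}
\end{corollary}
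\begin{proof}
For fKdV we may take $c=1$ by scaling. Then (P1) is Theorem \ref{Th: log-concave} if $\alpha>1$, while $g=e^{-|\xi|}$ if $\alpha=1$. By Theorem \ref{Th: Gaussian}, $g(\sqrt r)=\int(4\pi s)^{-1/2}e^{-r/(4s)}d\nu(s)$, which is log-convex by H\"older's inequality. The bound $|x^n\partial_x^ne^{-sx^2}|\leq C_ne^{-sx^2/4}$ gives $|x^n\partial_x^nQ_1(x)|\leq C_nQ_1(x/2)$. Together with Theorem \ref{Th: FL} and $\Lambda Q_1=Q_1+xQ_1'/\alpha$, this proves \eqref{Eq: decay}.

For ILW, \eqref{Eq: decay} is clear from \eqref{Eq: Joseph}. With $\sigma:=\pi/k>\delta$,
\begin{equation*}
    g(\xi)=\frac{\sinh(\delta\xi)}{\sinh(\sigma\xi)}=\frac\delta\sigma\prod_{n\geq1}\frac{n^2\pi^2+\delta^2\xi^2}{n^2\pi^2+\sigma^2\xi^2}.
\end{equation*}
Each factor is completely monotone in $\xi^2$, which gives (P2). Finally, $\ell=\sigma\coth(\sigma\xi)-\delta\coth(\delta\xi)$ is odd and bounded, and $\ell'=\delta^2/\sinh^2(\delta\xi)-\sigma^2/\sinh^2(\sigma\xi)>0$.
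\end{proof}

\section{Orbital and asymptotic stability of solitary waves}\label{Sec: stability}
From here on, $m$ is any of the symbols \eqref{Eq: symbols}. We fix $c_0>0$, write $Q:=Q_{c_0}$, $\Lambda Q:=\Lambda Q_{c_0}$, $\Lc:=\Lc_{c_0}$ and $g:=\widehat Q$, and measure the size of a function near the wave by
\begin{equation*}
    N(f):=|\jp x^{-1}f|_2.
\end{equation*}
Section \ref{Sec: spectral} treats the linearized equation, Section \ref{Sec: smoothing} proves a nonlinear smoothing estimate, and Section \ref{Sec: decay} combines them. Pairing a large-scale weighted estimate with a second estimate near the wave is a strategy used in \cite{KMM,CM} for other equations.

\subsection{Spectral conditions}\label{Sec: spectral}
Let $\Omega(\xi):=\xi(m(\xi)+c_0)$; its derivative is locally Lipschitz and at least $c_0$. Let $\mathcal Z$ be the space of functions $z$ with $\jp\xi^nz\in H^1$ for all $n$. It contains $g$, and it is preserved by
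\begin{equation*}
    Hz:=\Omega z-2g*(\xi z).
\end{equation*}
Note that $iH\widehat v$ is the Fourier transform of $\Lc\partial_xv$. Our virial operator is
\begin{equation*}
    S:=\beta\partial_\xi+\frac12\beta',\qquad\text{where}\qquad\beta(\xi):=\frac2{g(\xi)^2}\int_{|\xi|}^\infty\eta\,g(\eta)^2d\eta.
\end{equation*}
The weight $\beta$ is even and positive, and it is chosen so that
\begin{equation}\label{Eq: beta}
    \beta'=2\beta\ell-2\xi,\qquad\text{that is,}\qquad Sg=-\xi g.
\end{equation}

\begin{lemma}[\textbf{Positivity of the virial kernel}]\label{Lemma: K}
We have $\beta+|\beta'|\lesssim\jp\xi$, and the symmetric kernel
\begin{equation*}
    K(\xi,\eta):=g(\xi-\eta)\Big[2\ell(\xi-\eta)\big(\xi\beta(\eta)-\eta\beta(\xi)\big)+\eta\beta'(\xi)+\xi\beta'(\eta)\Big]
\end{equation*}
is positive a.e.\ in $\R^2$.
\end{lemma}
\begin{proof}
For $\xi>0$, two changes of variables give
\begin{equation*}
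    \beta(\xi)=\int_0^\infty\frac{g(\sqrt{\xi^2+s})^2}{g(\xi)^2}\,ds,\qquad\frac{\beta(\xi)}\xi=2\int_0^\infty\Big(1+\frac s\xi\Big)\frac{g(\xi+s)^2}{g(\xi)^2}\,ds.
\end{equation*}
By (P2), $\beta$ is non-decreasing on $(0,\infty)$. By (P1), $\beta/\xi$ is strictly decreasing there. With \eqref{Eq: beta}, this gives the growth bounds.

Since $K(\xi,\eta)=K(\eta,\xi)=K(-\xi,-\eta)$, there are two cases to consider. If $\xi>\eta>0$, the first term in the bracket is positive and the other two are nonnegative. If $\xi>0$ and $\eta=-s<0$, then by \eqref{Eq: beta} the bracket equals
\begin{equation*}
    2s\beta(\xi)\big(\ell(\xi+s)-\ell(\xi)\big)+2\xi\beta(s)\big(\ell(\xi+s)-\ell(s)\big)+4\xi s,
\end{equation*}
which is positive by (P1).
\end{proof}

Given $\omega\in\R$, let $\xi_0$ be the only solution of $\Omega(\xi_0)=\omega$, and set
\begin{equation}\label{Eq: r}
    r(\xi):=\frac{\xi-\xi_0}{\Omega(\xi)-\omega}=\Big(\int_0^1\Omega'\big(\xi_0+s(\xi-\xi_0)\big)\,ds\Big)^{-1}.
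\end{equation}
Then $r>0$, and both $r$ and $\xi r$ are bounded and Lipschitz on $\R$.

\begin{theorem}[\textbf{Absence of embedded eigenvalues}]\label{Th: virial}
For every $z\in\mathcal Z$,
\begin{equation}\label{Eq: virial}
    2\operatorname{Re}\jp{SHz,z}=\frac12\iint K(\xi,\eta)g(\xi)g(\eta)\Big|\frac{z(\xi)}{g(\xi)}-\frac{z(\eta)}{g(\eta)}\Big|^2d\xi\,d\eta.
\end{equation}
If $v\in H^\infty$, $\omega\in\R$ and $\Lc\partial_xv=i\omega v$, then $v$ is a multiple of $Q$. In particular, $\partial_x\Lc$ has no nonzero imaginary eigenvalue in $L^2$.
\end{theorem}
\begin{proof}
\emph{Step 1: the identity.} The operator $S$ is antisymmetric on $\mathcal Z$, and $[S,\Omega]=\beta\Omega'$. The operator $z\mapsto S(2g*(\xi z))$ has kernel $\big(2\beta(\xi)g'(\xi-\eta)+\beta'(\xi)g(\xi-\eta)\big)\eta$, and $K$ is the sum of this kernel and its transpose. Denoting also by $K$ the associated integral operator, we get
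\begin{equation}\label{Eq: bilinear}
    \jp{SHz_1,z_2}+\jp{z_1,SHz_2}=\jp{z_1,(\beta\Omega'-K)z_2},\qquad z_1,z_2\in\mathcal Z.
\end{equation}
Since $\Lc Q'=0$, we have $Hg=0$ and $\jp{Hz_1,\xi g}=0$. By \eqref{Eq: beta}, $\jp{SHz_1,g}=\jp{Hz_1,\xi g}$, so the left-hand side of \eqref{Eq: bilinear} vanishes for $z_2=g$. Hence $Kg=\beta\Omega'g$. Expanding the square, the right-hand side of \eqref{Eq: virial} is therefore $\jp{z,(\beta\Omega'-K)z}$. All the integrals converge absolutely, by Tonelli's theorem and the bound $0\leq K\lesssim g(\xi-\eta)\jp\xi\jp\eta$.

\emph{Step 2: regularity of eigenfunctions.} Let $z:=\widehat v$. Then $(\Omega-\omega)z=F:=-2i\,\widehat{Qv'}$. By \eqref{Eq: decay}, $\jp\xi^nF\in H^2$ for every $n$. Since $z\in L^2$, we must have $F(\xi_0)=0$, and so
\begin{equation*}
    z(\xi)=r(\xi)\int_0^1F'\big(\xi_0+s(\xi-\xi_0)\big)\,ds
\end{equation*}
belongs to $H^1_{\rm loc}$. Using $z=F/(\Omega-\omega)$ away from $\xi_0$, we conclude that $z\in\mathcal Z$.

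\emph{Step 3: conclusion.} We have $\operatorname{Re}\jp{SHz,z}=\omega\operatorname{Re}\jp{Sz,z}=0$. By \eqref{Eq: virial} and Lemma \ref{Lemma: K}, $z/g$ is constant.

Finally, suppose that $\partial_x\Lc W=i\omega W$, with $W\in L^2$ and $\omega\neq0$. Then $W\in H^\infty$ by a bootstrap, and $v=\Lc W$ is a multiple of $Q$. Thus $i\omega v=\Lc\partial_xv=0$, and $i\omega W=\partial_xv=0$.
\end{proof}

We also need to exclude solutions that radiate to the left. Step 2 below is an argument in the style of Agmon \cite{Agmon}; see also \cite{PW}. Note that $\jp x\Lc\chi'\in L^2$ for every Schwartz function $\chi$, so $\partial_x\Lc W$ is a tempered distribution whenever $N(W)<\infty$.

\begin{proposition}[\textbf{Absence of outgoing solutions}]\label{Prop: outgoing}
Let $\omega\in\R$ and $a\in\C$. Suppose that $N(W)<\infty$, that $\int_1^\infty|W|^2x^{-1}dx<\infty$, and that
\begin{equation*}
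    i\omega W=\partial_x\Lc W+aQ',\qquad\jp{W,Q}=\jp{W,Q'}=0.
\end{equation*}
Then $W=0$.
\end{proposition}
\begin{proof}
\emph{Step 1: a representation of $W$.} Let $h:=2QW-aQ$. By \eqref{Eq: decay}, $\jp xh\in L^2$, so $\widehat h\in H^1$. We have $\widehat W\in H^{-1}$, and the equation reads $(\Omega-\omega)\widehat W=\xi\widehat h$. Multiplying by the Lipschitz function $r$ of \eqref{Eq: r}, we get
\begin{equation*}
    (\xi-\xi_0)\widehat W=\xi r\widehat h=:\widehat f\in H^1.
\end{equation*}
Thus $\jp xf\in L^2$, $f\in L^1$ and $(e^{-i\xi_0x}W)'=ie^{-i\xi_0x}f$. The limit of $e^{-i\xi_0x}W$ at $+\infty$ exists, and it vanishes by hypothesis. Therefore
\begin{equation*}
    W(x)=-i\int_x^\infty e^{i\xi_0(x-y)}f(y)\,dy.
\end{equation*}

\emph{Step 2: $W$ belongs to $L^2$.} For $\sigma>0$, define $W_\sigma$ by inserting the factor $e^{\sigma(x-y)}$ in this integral. Then $\widehat{W_\sigma}=\widehat f/(\xi-\xi_0+i\sigma)$, and $W_\sigma\to W$ point-wise and boundedly as $\sigma\to0$. Since $h\in L^1$,
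\begin{equation*}
    \operatorname{Im}\jp{W,h}=\lim_{\sigma\to0}2\pi\operatorname{Im}\int\frac{\xi r|\widehat h|^2}{\xi-\xi_0+i\sigma}\,d\xi=-2\pi^2\xi_0r(\xi_0)|\widehat h(\xi_0)|^2.
\end{equation*}
But $\jp{W,h}=2\int Q|W|^2$ is real, because $\jp{W,Q}=0$. Hence $\widehat f(\xi_0)=0$. It follows that $|W(x)|$ is bounded both by $\int_x^\infty|f|$ and by $\int_{-\infty}^x|f|$, and Hardy's inequality gives $W\in L^2$.

\emph{Step 3: conclusion.} A bootstrap gives $W\in H^\infty$, and $v:=\Lc W$ satisfies $\Lc\partial_xv=i\omega v$. By Theorem \ref{Th: virial}, $\Lc W$ is a multiple of $Q$. By Proposition \ref{Prop: L}, $W\in\operatorname{span}\{\Lambda Q,Q'\}$, and the two orthogonality conditions force $W=0$.
\end{proof}

We turn this into an estimate. For $R\geq1$, define the Hilbert norm
\begin{equation*}
    \|W\|_R^2:=\sum_j\jp j^{-3/2}e_j(W)+\int_1^R\frac{|W|^2}x\,dx.
\end{equation*}

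\begin{corollary}\label{Cor: resolvent}
For every $\theta>0$ there is $R\geq1$ with the following property. If $\omega\in\R$, $a\in\C$, $W\in H^\infty$ and $F:=i\omega W-\partial_x\Lc W-aQ'$, then
\begin{equation*}
    N(W)^2\leq\theta\big(\|W\|_R^2+|a|^2\big)+R\Big(\|F\|_{H^{-2}(-R,R)}^2+|\jp{W,Q}|^2+|\jp{W,Q'}|^2\Big).
\end{equation*}
\end{corollary}
\begin{proof}
Otherwise, for each $R=n$ there is a counterexample $(\omega_n,a_n,W_n)$ with $N(W_n)=1$. Then $\|W_n\|_n^2+|a_n|^2\leq1/\theta$, the distributions $F_n$ tend to $0$, and so do $\jp{W_n,Q}$ and $\jp{W_n,Q'}$. By Rellich's theorem, and since $3/2<2$, along a subsequence we have $a_n\to a$ and $N(W_n-W)\to0$. The limit satisfies $N(W)=1$ and $\int_1^\infty|W|^2x^{-1}dx\leq1/\theta$. The distributions $i\omega_nW_n$ converge and $W\neq0$, so $\omega_n$ converges. The limit contradicts Proposition \ref{Prop: outgoing}.
\end{proof}

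\subsection{Modulation and local smoothing}\label{Sec: smoothing}
Fix also $\gamma\in(0,c_0)$. Constants may now depend on $m$, $c_0$ and $\gamma$.

\begin{definition}[\textbf{Close solution}]
A solution $u\in C(\R;H^\infty)$ of \eqref{Eq: main} is $\epsilon$-close on $[0,T]$ if there are $C^1$ functions $c$ and $\rho$ such that $w(t):=u(\cdot+\rho(t),t)-Q_{c(t)}$ satisfies
\begin{equation}\label{Eq: orthogonality}
    \jp{w,Q_c}=\jp{w,Q_c'}=0,\qquad|w|_2+|c-c_0|\leq\epsilon\qquad\text{on }[0,T].
\end{equation}
We then write $a:=\dot\rho-c$ and $G(t):=\int_0^tN(w(s))^2ds$.
\end{definition}

At $u=Q$, the Jacobian of the two orthogonality conditions with respect to $(c,\rho)$ is diagonal, with nonzero entries $-\jp{\Lambda Q,Q}$ and $|Q'|_2^2$. By the implicit function theorem, if $|u(0)-Q|_2$ is small, the decomposition exists with $|w(0)|_2+|c(0)-c_0|\lesssim|u(0)-Q|_2$. It can be continued while $|w|_2+|c-c_0|$ stays small, and it depends continuously on $u\in C([0,T];L^2)$. The remainder solves
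\begin{equation}\label{Eq: w}
    \partial_tw=\partial_x(\Lc_cw-w^2)+a\,\partial_x(Q_c+w)-\dot c\,\Lambda Q_c.
\end{equation}
Differentiating \eqref{Eq: orthogonality}, and using $\Lc_cQ_c'=0$ and $\Lc_cQ_c''=2(Q_c')^2$, we find
\begin{equation}\label{Eq: modulation}
\begin{aligned}
    \dot c\,\jp{Q_c-w,\Lambda Q_c}&=\jp{w^2,Q_c'},\\
    a\big(|Q_c'|_2^2-\jp{w,Q_c''}\big)&=2\jp{w,(Q_c')^2}-\jp{w^2,Q_c''}-\dot c\,\jp{w,\Lambda Q_c'}.
\end{aligned}
\end{equation}
Moreover, $|u|_2^2=|Q_c|_2^2+|w|_2^2$ is conserved. So, for small $\epsilon$, \eqref{Eq: decay} gives
\begin{equation}\label{Eq: basic}
    |a|\lesssim N(w),\qquad|\dot c|\lesssim N(w)^2,\qquad|w(t)|_2^2\leq|w(0)|_2^2+CG(t).
\end{equation}

\begin{lemma}[\textbf{Almost monotonicity}]\label{Lemma: monotonicity}
There are $A\geq1$ and $\epsilon_1,C>0$ with the following property. Let $u$ be $\epsilon_1$-close on $[0,T]$, and let $y$ be an affine function of $t$ with $\dot y\geq-c_0+\gamma/4$. Then
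\begin{equation*}
    \Phi(t,y):=\int\Big(\frac12+\frac1\pi\arctan\frac{x-y}A\Big)w(x,t)^2dx
\end{equation*}
satisfies
\begin{equation}\label{Eq: monotonicity}
    \frac d{dt}\Phi(t,y(t))+\frac1C\sum_j\frac{e_j(w)}{\jp{j-y}^2}\leq\frac{C}{1+y_+}N(w)^2.
\end{equation}
Consequently, with $C_1$ independent of $R$,
\begin{equation}\label{Eq: smoothing}
    \int_0^t\big(\|w\|_R^2+a^2\big)\,ds\leq C_1G(t)+C_R|w(0)|_2^2,\qquad0\leq t\leq T.
\end{equation}
\end{lemma}
\begin{proof}
With $\varphi$ as in Lemma \ref{Lemma: dispersive}, equation \eqref{Eq: w} gives
\begin{align*}
    \frac{d\Phi}{dt}={}&2\int\varphi w\,\partial_xMw-(c+a+\dot y)\int\varphi'w^2+\frac43\int\varphi'w^3+2\int Q_c\varphi'w^2\\
    &-2\int\varphi Q_c'w^2+2a\int\varphi Q_c'w-2\dot c\int\varphi\Lambda Q_c\,w.
\end{align*}
For small $\epsilon_1$ we have $c+a+\dot y\geq3\gamma/16$. Fix $A$ so that $C/A\leq\gamma/16$ in Lemma \ref{Lemma: dispersive}. Outside a fixed compact set $2Q_c\leq\gamma/16$, and on that set $\varphi'\lesssim\jp y^{-2}$. Hence the first, second and fourth terms add up to at most
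\begin{equation*}
    -\frac1C\sum_j\varphi'(j)e_j(w)+C\jp y^{-2}N(w)^2.
\end{equation*}
The cubic term is absorbed by this sum when $\epsilon_1$ is small, because
\begin{equation*}
    \int_{I_j}|w|^3\leq|w|_2\|w\|_{L^4(I_j)}^2\lesssim\epsilon_1e_j(w).
\end{equation*}
Finally, distinguishing $x\leq y/2$ from $x>y/2$, we see that $\varphi(x)\lesssim\jp x/(1+y_+)$. By \eqref{Eq: decay}, \eqref{Eq: basic} and the Cauchy-Schwarz inequality, each term in the second line is then $\lesssim N(w)^2/(1+y_+)$ in absolute value. This proves \eqref{Eq: monotonicity}.

Taking $y\equiv j$ and using $0\leq\Phi\leq|w|_2^2$, we get
\begin{equation*}
    \int_0^te_j(w)\,ds\lesssim|w(0)|_2^2+\frac{G(t)}{1+j_+}.
\end{equation*}
The series $\sum\jp j^{-3/2}$ and $\sum_{j\geq1}j^{-2}$ converge, and \eqref{Eq: smoothing} follows.
\end{proof}

\subsection{Local decay and stability}\label{Sec: decay}
Estimate \eqref{Eq: smoothing} bounds a strong norm by $G$, while Corollary \ref{Cor: resolvent} bounds $G$ by a small multiple of that norm. We now close this loop.

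\begin{proposition}[\textbf{Local decay}]\label{Prop: local decay}
There are $\epsilon_2,C>0$, independent of $T$, such that $G(T)\leq C|w(0)|_2^2$ for every solution that is $\epsilon_2$-close on $[0,T]$.
\end{proposition}
\begin{proof}
\emph{Step 1: freezing the speed.} Let $u$ be $\epsilon$-close on $[0,T]$, with $\epsilon\leq\epsilon_1$. Write \eqref{Eq: w} as $\partial_tw=\partial_x\Lc w+aQ'+f$, where
\begin{equation*}
    f:=\partial_x\big((c-c_0+a)w-2(Q_c-Q)w-w^2\big)+a(Q_c'-Q')-\dot c\,\Lambda Q_c.
\end{equation*}
By \eqref{Eq: decay}, \eqref{Eq: orthogonality}, \eqref{Eq: basic} and the embedding $L^1\subset H^{-1}$, for each $R\geq1$,
\begin{equation}\label{Eq: errors}
    \|f\|_{H^{-2}(-R,R)}+|\jp{w,Q}|+|\jp{w,Q'}|\leq C_R\,\epsilon N(w).
\end{equation}
Also $G'\leq|w|_2^2$, so \eqref{Eq: basic} and Gronwall's lemma give
\begin{equation}\label{Eq: Gronwall}
    G(t)\leq Ce^{Ct}|w(0)|_2^2.
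\end{equation}

\emph{Step 2: an estimate away from the final time.} Let $R$ be given by Corollary \ref{Cor: resolvent} for $\theta=1/(4C_1)$. For $\tau\geq1$ and $2\tau\leq t\leq T$, let $\zeta(s):=\min\{1,s/\tau,(t-s)/\tau\}_+$. Apply the corollary to the Fourier transforms in time of $\zeta w$ and $\zeta a$; then $F$ is the transform of $\zeta f+\zeta'w$. Integrating in $\omega$, and using Plancherel's theorem, \eqref{Eq: smoothing} and \eqref{Eq: errors}, we obtain
\begin{equation*}
    G(t-\tau)-G(\tau)\leq\int\zeta^2N(w)^2ds\leq\Big(\frac14+C_R(\epsilon^2+\tau^{-2})\Big)G(t)+C_R|w(0)|_2^2.
\end{equation*}
Fix $\tau$ large. Using \eqref{Eq: Gronwall} to bound $G(\tau)$, we find, for all small $\epsilon$,
\begin{equation}\label{Eq: doubling}
    G(t-\tau)\leq\frac12G(t)+C_2|w(0)|_2^2,\qquad\tau\leq t\leq T.
\end{equation}
Iterating this and using \eqref{Eq: basic},
\begin{equation}\label{Eq: backward}
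    |w(T-s)|_2^2\lesssim2^{-s/\tau}G(T)+|w(0)|_2^2,\qquad0\leq s\leq T.
\end{equation}

\emph{Step 3: a limiting linear solution.} Suppose that the proposition is false. Then there are solutions, $1/n$-close on $[0,T_n]$, with $b_n^2:=G_n(T_n)>n|w_n(0)|_2^2$. By \eqref{Eq: Gronwall}, $T_n\to\infty$. Set $V_n(t):=w_n(T_n+t)/b_n$ for $-T_n\leq t\leq0$. By \eqref{Eq: backward} and \eqref{Eq: doubling},
\begin{equation*}
    |V_n(t)|_2^2\lesssim2^{t/\tau}+\frac1n,\qquad\int_{-\tau}^0N(V_n)^2dt\geq\frac12-\frac{C_2}n.
\end{equation*}
By \eqref{Eq: basic}, the first bound also holds for $a_n(T_n+t)^2/b_n^2$. On bounded time intervals, $V_n$ is bounded in $L^2_tH^{1/2}_{\rm loc}$ by \eqref{Eq: smoothing}, and $\partial_tV_n$ is bounded in $L^2_tH^{-3}_{\rm loc}$ by Step 1.

By the Aubin-Lions lemma, a subsequence of $V_n$ converges in $L^2$ on bounded subsets of $\R\times(-\infty,0)$. Since $|V_n|_2$ is bounded, the limit $V$ satisfies $\int_{-\tau}^0N(V)^2dt\geq1/2$. Let $a_\infty$ be a weak limit of $a_n(T_n+\cdot)/b_n$. By \eqref{Eq: errors}, for $t<0$,
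\begin{equation*}
    \partial_tV=\partial_x\Lc V+a_\infty Q',\qquad\jp{V,Q}=\jp{V,Q'}=0,\qquad|V|_2^2+a_\infty^2\lesssim2^{t/\tau}.
\end{equation*}

\emph{Step 4: conclusion.} Let $\tilde V$ and $\tilde a$ be the convolutions in time of $V$ and $a_\infty$ with a function in $C_c^\infty(0,\infty)$. They satisfy the same three relations, and so do their time derivatives. Since $\|h\|_{H^\alpha}\lesssim|h|_2+|\partial_x\Lc h|_2$ for $h\in L^2$, the function $\tilde V$ is $C^1$ with values in $H^\alpha$, and tends to $0$ in $H^\alpha$ as $t\to-\infty$. Moreover, $\Lc\tilde V\in H^1$, and
\begin{equation*}
    \frac d{dt}\jp{\Lc\tilde V,\tilde V}=2\jp{\Lc\tilde V,\partial_x\Lc\tilde V+\tilde aQ'}=0.
\end{equation*}
Thus $\jp{\Lc\tilde V,\tilde V}\equiv0$, and $\tilde V=0$ by Proposition \ref{Prop: L}. The mollifier was arbitrary, so $V=0$, which contradicts Step 3.
\end{proof}

The main theorem follows by a continuity argument.

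\begin{theorem}[\textbf{Orbital and asymptotic stability in $\boldsymbol{L^2}$}]\label{Th: main}
Consider fKdV with $1\leq\alpha<2$, or ILW with $\delta>0$. For every $0<\gamma<c_0$ there are $\epsilon_0,C>0$ with the following property. Let $u_0\in L^2$ be real, with $\epsilon:=|u_0-Q_{c_0}|_2<\epsilon_0$, and let $u$ be the solution of \eqref{Eq: main} given by Theorem \ref{Th: GWP}. Then there are $C^1$ functions $c,\rho$ on $[0,\infty)$ and a number $c_\infty>0$ such that, with $w(t):=u(\cdot+\rho(t),t)-Q_{c(t)}$:
\begin{enumerate}
    \item $|w(t)|_2+|c(t)-c_0|\leq C\epsilon$ for all $t\geq0$;
    \item $\displaystyle\int_0^\infty\Big(|\dot c(t)|+\int_\R\frac{w(x,t)^2}{1+x^2}\,dx\Big)dt\leq C\epsilon^2$;
    \item as $t\to\infty$, we have $c(t)\to c_\infty$, $\dot\rho(t)\to c_\infty$, and
    \begin{equation*}
        \big\|u(\cdot,t)-Q_{c_\infty}(\cdot-\rho(t))\big\|_{L^2(x>\gamma t)}\longrightarrow0.
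    \end{equation*}
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: smooth data.} Let $u_0\in H^\infty$, and assume, as we may, that $\epsilon_2\leq\epsilon_1$. As long as $u$ is $\epsilon_2$-close on $[0,T]$, Proposition \ref{Prop: local decay} and \eqref{Eq: basic} give items 1 and 2 on $[0,T]$, with $C$ independent of $T$. If $C\epsilon_0\leq\epsilon_2/2$, the decomposition can be continued for all times, and both items hold on $[0,\infty)$. By \eqref{Eq: monotonicity}, for $0\leq t_1\leq t$ and $y\in\R$,
\begin{equation}\label{Eq: transport}
    \Phi(t,y)\leq\Phi\big(t_1,\,y+(c_0-\tfrac\gamma4)(t-t_1)\big)+C\int_{t_1}^tN(w)^2ds.
\end{equation}

\emph{Step 2: data in $L^2$.} Approximate $u_0$ by data in $H^\infty$. By Theorem \ref{Th: GWP}, the corresponding $c$, $\rho$ and $w$ converge locally uniformly in time, the last one in $L^2$. By \eqref{Eq: modulation}, so do $\dot c$ and $\dot\rho$. Hence items 1 and 2, \eqref{Eq: basic} and \eqref{Eq: transport} hold for $u$.

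\emph{Step 3: convergence.} By item 2, $c(t)$ has a limit $c_\infty$, and $|c_\infty-c_0|<\gamma/2$ if $\epsilon_0$ is small. Take $y=y_t:=-(c_0-\gamma/2)t$ in \eqref{Eq: transport}, and let $t\to\infty$ with $t_1$ fixed. The second argument of $\Phi(t_1,\cdot)$ tends to $+\infty$, so that term tends to $0$ by dominated convergence. Thus
\begin{equation*}
    \limsup_{t\to\infty}\int_{x>y_t}w(x,t)^2dx\leq2\limsup_{t\to\infty}\Phi(t,y_t)\leq2C\int_{t_1}^\infty N(w)^2ds.
\end{equation*}
Letting $t_1\to\infty$, we obtain $\|w(t)\|_{L^2(x>y_t)}\to0$. In particular $N(w(t))\to0$, so $\dot\rho\to c_\infty$ by \eqref{Eq: basic}. Finally,
\begin{equation*}
    \frac{\rho(t)+y_t}t\longrightarrow c_\infty-c_0+\frac\gamma2<\gamma,
\end{equation*}
so for large $t$ the region $x>\gamma t$ is contained in $x-\rho(t)>y_t$. Since $Q_{c(t)}\to Q_{c_\infty}$ in $L^2$, item 3 follows.
\end{proof}

\begin{remark}
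If in addition $u_0\in H^{\alpha/2}$, the conservation laws keep $u$ bounded in $H^{\alpha/2}$. Item 3 then gives $u(\cdot+\rho(t),t)\rightharpoonup Q_{c_\infty}$ in the energy space, as in \cite{KM,MM}. Our argument does not cover $\alpha<1$, where $\widehat Q$ is not log-concave near the origin, nor higher powers in the nonlinearity.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{ABFS} L. Abdelouhab, J. L. Bona, M. Felland and J.-C. Saut, \emph{Nonlocal models for nonlinear, dispersive waves}, Phys. D \textbf{40} (1989).
\bibitem{Agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975).
\bibitem{Albert} J. P. Albert, \emph{Positivity properties and stability of solitary-wave solutions of model equations for long waves}, Comm. Partial Differential Equations \textbf{17} (1992).
\bibitem{AB} J. P. Albert and J. L. Bona, \emph{Total positivity and the stability of internal waves in stratified fluids of finite depth}, IMA J. Appl. Math. \textbf{46} (1991).
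\bibitem{ABH} J. P. Albert, J. L. Bona and D. B. Henry, \emph{Sufficient conditions for stability of solitary-wave solutions of model equations for long waves}, Phys. D \textbf{24} (1987).
\bibitem{BKV} R. Badreddine, R. Killip and M. Vi\c{s}an, \emph{Orbital stability of Benjamin-Ono multisolitons}, preprint (2025).
\bibitem{BSS} J. L. Bona, P. E. Souganidis and W. A. Strauss, \emph{Stability and instability of solitary waves of Korteweg-de Vries type}, Proc. Roy. Soc. London Ser. A \textbf{411} (1987).
\bibitem{CLOP} A. Chapouto, G. Li, T. Oh and D. Pilod, \emph{Deep-water limit of the intermediate long wave equation in $L^2$}, Math. Res. Lett. \textbf{31} (2024).
\bibitem{CM} S. Cuccagna and M. Maeda, \emph{The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, J. Funct. Anal. \textbf{288} (2025).
\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. \textbf{210} (2013).
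\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. \textbf{69} (2016).
\bibitem{HIKK} S. Herr, A. D. Ionescu, C. E. Kenig and H. Koch, \emph{A para-differential renormalization technique for nonlinear dispersive equations}, Comm. Partial Differential Equations \textbf{35} (2010).
\bibitem{IS} M. Ifrim and J.-C. Saut, \emph{The lifespan of small data solutions for Intermediate Long Wave equation (ILW)}, Comm. Partial Differential Equations \textbf{50} (2025).
\bibitem{IK} A. D. Ionescu and C. E. Kenig, \emph{Global well-posedness of the Benjamin-Ono equation in low-regularity spaces}, J. Amer. Math. Soc. \textbf{20} (2007).
\bibitem{JZZ} Y. Jiang, X. Zeng and H. S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.
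\bibitem{Joseph} R. I. Joseph, \emph{Solitary waves in a finite depth fluid}, J. Phys. A \textbf{10} (1977).
\bibitem{KM} C. E. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin-Ono equation}, Rev. Mat. Iberoam. \textbf{25} (2009).
\bibitem{KMR} C. E. Kenig, Y. Martel and L. Robbiano, \emph{Local well-posedness and blow-up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin-Ono equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011).
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. \textbf{24} (2022).
\bibitem{LPS} F. Linares, D. Pilod and J.-C. Saut, \emph{Remarks on the orbital stability of ground state solutions of fKdV and related equations}, Adv. Differential Equations \textbf{20} (2015).
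\bibitem{Martel} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. \textbf{38} (2006).
\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. \textbf{157} (2001).
\bibitem{MV} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003), no. 13.
\bibitem{MT} T. Mizumachi and N. Tzvetkov, \emph{$L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method}, RIMS K\^oky\^uroku Bessatsu \textbf{B49} (2014).
\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. \textbf{164} (1994).
\bibitem{Saut} J.-C. Saut, \emph{Benjamin-Ono and intermediate long wave equations: modeling, IST and PDE}, Fields Inst. Commun. \textbf{83}, Springer, 2019.
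\bibitem{SSV} R. L. Schilling, R. Song and Z. Vondra\v{c}ek, \emph{Bernstein Functions}, 2nd ed., De Gruyter, 2012.
\bibitem{Weinstein} M. I. Weinstein, \emph{Existence and dynamic stability of solitary wave solutions of equations arising in long wave propagation}, Comm. Partial Differential Equations \textbf{12} (1987).
\bibitem{Yupanqui} D. Yupanqui, \emph{Orbital stability and instability of slow and fast solitary waves of gILW}, arXiv preprint (November 2026).
\end{thebibliography}
\end{document}
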